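\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\Lf}{\mathcal{L}^{\mathrm{f}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
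\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{K-theory and polylogarithms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goncharov's conjecture describes the rational K-groups of a field as the cohomology of an explicit Lie coalgebra of multiple polylogarithms. In weight two it is Suslin's theorem on the Bloch group. It implies the vanishing conjecture of Beilinson and Soul\'e, and we prove the converse in characteristic $p$. If vanishing holds for fields of characteristic $p$, then for every such field the Lie coalgebra of formal multiple polylogarithms is the Lie coalgebra of mixed Tate motives, and it computes K-theory in all weights and degrees. Over an algebraically closed field, the decomposition relations of Kupers, Rudenko and Sierra are then a complete set of relations.
\end{abstract}
\maketitle

Suslin's theorem \cite{Su} expresses the indecomposable $K_3$ of a field through the five-term equation of the dilogarithm. Nori and Srinivas \cite{NS} recovered its rational form from the homology of their enriched Tits building. They asked for an analogue in the next degree, and they hoped for a link with the mixed Tate motives of \cite{BK} and \cite{BGSV}. This paper concerns that link, in all degrees, for fields of positive characteristic.

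Three Lie coalgebras, each graded by a positive integer called the weight, are attached to a field $F$. We describe them briefly here and precisely in section 0.

The first is the Lie coalgebra $\Lf(F)$ of \emph{formal multiple polylogarithms}. It was defined by Charlton, Matveiakin, Radchenko and Rudenko \cite{CMRR}, following Goncharov's construction of the higher Bloch groups \cite{G1}. It is spanned in weight $n$ by correlators $\Cor(x_0,\dots,x_n)$ with $x_i\in F$. Its relations are specialisations of functional equations in one rational variable.

The second is the \emph{Goncharov Lie coalgebra} $\sG(F)$ of Kupers, Rudenko and Sierra \cite{KRS1}, which is built from the homology of the groups $GL_n(F)$. It is spanned by the same correlators, subject to an explicit list of relations.

The third is the \emph{motivic Lie coalgebra} $\sL(F)$ of Bloch and Kriz \cite{BK}, defined by algebraic cycles.

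Goncharov's conjecture (\cite{G2}; we use the form given in \cite{CMRR}) is that $\Lf(F)$ is the Lie coalgebra of mixed Tate motives, and that its $i$-th cohomology in weight $n$ is the Adams eigenspace $K^{(n)}_{2n-i}(F)_\Q=H^i(F,\Q(n))$. Conjectures A.a and A.b of \cite{KRS1} say the same of $\sG(F)$. In positive weight a Lie coalgebra has no cohomology in degrees $i\leq 0$. So the formula, read for all $i$, forces the Beilinson--Soul\'e vanishing conjecture, which in characteristic $p$ reads
\begin{equation}\tag{V}
H^i(F,\Q(n))=0\quad\text{for $i\leq 0$, $n\geq 1$ and every field $F$ of characteristic $p$.}
\end{equation}
We show that this is the only obstruction.

\begin{theorem}\label{main}
For a prime $p$, the following are equivalent.
\begin{enumerate}
\item[(a)] The vanishing statement {\rm (V)} holds.
\item[(b)] For every field $F$ of characteristic $p$, every $n\geq1$ and every $i\in\Z$,
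\[H^i(\Lf(F))_n\cong K^{(n)}_{2n-i}(F)_\Q.\]
\item[(c)] The same holds with $\sG(F)$ in place of $\Lf(F)$, for every algebraically closed field $F$ of characteristic $p$.
\end{enumerate}
When they hold, there is a natural isomorphism $\Lf(F)\cong\sL(F)$ for every $F$ of characteristic $p$, and the Chevalley--Eilenberg algebra of $\Lf(F)$ is the minimal model of the algebra of motivic cochains of $F$. If $F$ is algebraically closed, then also $\Lf(F)\cong\sG(F)$.
\end{theorem}

Thus (V) yields generators and a complete set of relations for mixed Tate motives in characteristic $p$. It also yields a closed form for all the rationalised groups $L_m(F)$ of Nori and Srinivas (Corollary~\ref{closedform}). We do not prove (V), and we have no such theorem in characteristic zero.

The cohomological formula was previously known for general fields when $i=n$, when $n=2$ and $i\geq 1$ \cite{Su}, and when $i=n-1$ \cite{Bo}. Weight three is treated in \cite{KRS1}, up to a term that vanishes if $K_4^{(2)}(F)_\Q=0$. In all weights, the closest result is that of \cite{KRS2}, which proves $\sG(F)\cong\sL(F)$ for number fields and has comparable results in transcendence degree one over a finite field. For those fields the K-groups are known, and the answer is a cofree Lie coalgebra. For the fields considered here the K-groups are unknown, and the cohomological dimension is unbounded.

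The proof has two halves. First we show that polylogarithms span $\sL(F)$. The symbol map, which is the central arrow in the exact sequence of \cite{NS}, makes K-theory a module over the exterior algebra on $F^\times$. We divide out by this action. On the side of polylogarithms, Frobenius shows that the result has no cohomology above degree one. On the side of K-theory, the vanishing theorem of Galatius, Kupers and Randal-Williams \cite{GKR2} shows that it can have no generators other than polylogarithms.

The second half finds the relations. A motivic relation over a finitely generated field is lifted to a rational function field, and is there exhibited as the residue of a motive of the next weight. That motive is a polylogarithm by the first half. The residue of a polylogarithm specialises to zero for formal reasons, and so the relation was a formal one.

Several ingredients come from earlier work. The use of Rognes' rank filtration \cite{Ro} to map K-theory to $\sG(F)$ is that of \cite{KRS1,KRS2}. The quasi-shuffle relation for polylogarithms with leading zeros, and the deconcatenation formula for their truncated cobracket, are due to Rudenko \cite{Ru}. Separating weights by distribution relations is the idea behind the surjectivity theorem of \cite{CGRR}. Ordering the points of the affine line by degree is the method of Milnor and of Bass and Tate \cite{BT}.

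Section 0 fixes notation and states the results we quote. Sections 1 and 2 deal only with polylogarithms and do not use (V). Sections 3 and 4 give the generators, and sections 5 and 6 give the relations. Lemmas, propositions and corollaries share one numbering.

\setcounter{section}{-1}
\section{Assumptions and Notation}

Vector spaces and chain complexes are over $\Q$. Fields are infinite unless the contrary is stated. From section 2 onwards they have characteristic $p$.

\begin{center}\emph{Lie coalgebras and symbols}\end{center}
For a Lie coalgebra $(\sC,\delta)$ graded by positive weights, $C^*(\sC)=\Lambda^*\sC$ is its Chevalley--Eilenberg algebra and $H^i(\sC)_n$ is the weight $n$ part of its cohomology. We put $\ol\sC=\sC/\sC_1$. The \emph{symbol} is the unique morphism from $\sC$ to the cofree Lie coalgebra on $\sC_1$ that is the identity in weight one. Its values are combinations of words modulo shuffle products. It is injective if $\delta$ is injective in all weights $\geq2$.

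\begin{center}\emph{Formal multiple polylogarithms}\end{center}
The following is taken from \cite[\S2]{CMRR}. The space $\sA_n(F)$ is spanned by the tuples $(x_0,\dots,x_n)\in F^{n+1}$. These are invariant under cyclic permutation, under translation, and for $n\geq 2$ under scaling. One also imposes $(0,\dots,0)=(1,0,\dots,0)=0$, and $(0,xy)=(0,x)+(0,y)$ for $x,y\in F^\times$. Thus $\sA_1(F)=F^\times_\Q$. With indices modulo $n+1$, the formula
\begin{equation}\label{cobracket}
\delta(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}(x_j,x_{j+1},\dots,x_{j+i})\wedge(x_j,x_{j+i+1},\dots,x_{j+n})
\end{equation}
makes $\sA(F)$ a Lie coalgebra. Picture the $x_i$ as the vertices of a polygon. Each term then comes from a cut running from a vertex to a side.

For $a\in\mathbb{P}^1(F)$ there is a morphism of Lie coalgebras $\Sp_a:\sA(F(t))\to\sA(F)$. To compute it on a nonconstant tuple, translate the tuple and scale it by a power of the uniformiser until it is regular at $a$ with nonconstant value, and take that value.

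One puts $\Lf_1=\sA_1$. For $n\geq2$, the space $\Lf_n(F)$ is the quotient of $\sA_n(F)$ by the elements $\Sp_0\rho-\Sp_1\rho$, where $\rho\in\sA_n(F(t))$ has zero cobracket in $\Lambda^2\Lf(F(t))$. Both $\delta$ and $\Sp_a$ descend to $\Lf$. A change of the coordinate $t$ gives:
\begin{equation}\label{rigid}
\text{if $\xi\in\Lf_n(F(t))$, $n\geq2$ and $\delta\xi=0$, then $\Sp_a\xi$ is independent of $a$.}
\end{equation}
The class of a tuple $x$ is written $\Cor(x)$. For finite $F$ one sets $\Lf(F)=0$.

\begin{center}\emph{The Goncharov Lie coalgebra}\end{center}
We write $Q$ for the derived indecomposables of an augmented $E_\infty$-algebra. Block sum makes $R=\bigoplus_n C_*(BGL_n(F))$ a graded $E_\infty$-algebra. By \cite{GKR2},
\begin{equation}\label{vanishing}
H_d(QR)_n=0\quad\text{for $n\geq2$ and $d<2n-1$.}
\end{equation}
By definition $\sG_n(F)=H_{2n-1}(QR)_n$. The cobracket comes from the quadratic part of the differential of a minimal model of $R$.

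We use Theorems C.a--C.c of \cite{KRS1}. They give $\sG_1(F)=F_\Q^\times$, and they present $\sG_n(F)$ by generators $\Cor(x_0,\dots,x_n)$, with the $x_i$ not all equal. The relations are translation invariance, cyclic symmetry, the shuffle relations in $x_1,\dots,x_n$, and the \emph{decomposition relations}
\begin{equation}\label{decomp}
\Cor(x)-\Cor(y)=\sum_{(e_1,\dots,e_n)}\pm\Cor(0,z_{e_1},\dots,z_{e_n}),\qquad z_{ij}=\frac{x_i-x_j}{y_i-y_j}.
\end{equation}
Here the $e_k$ are edges on the vertex set $\{0,\dots,n\}$, and a term is omitted if one of its denominators is zero. The signed sum $S=\sum\pm[e_1|\dots|e_n]$ is the symbol of a tuple of $n+1$ independent variables. The edges of each word in $S$ form a spanning tree. The cobracket is given by \eqref{cobracket} when the $x_i$ are distinct. We put $\Cor(x)=0$ for a constant tuple $x$.

Let $\Lie(F)$ be the free Lie algebra on the set $F$. A combination $\phi$ of words of length $n$ in $F$, taken modulo shuffles, is a linear form on $\Lie(F)$. The shuffle relations allow us to write $\Cor(0,\phi)$.

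\begin{center}\emph{Motivic cochains}\end{center}
Our schemes $Y$ are spectra of fields or principal ideal domains that are filtered colimits of smooth $\Fp$-algebras. We write $\sN(Y)=\bigoplus_{n\geq0}R\Gamma(Y,\Q(n))$. It is a graded $E_\infty$-algebra with $\sN_0=\Q$. We use its standard properties: continuity, homotopy invariance, localisation, transfers, and the Chern character isomorphism with rational K-theory \cite{Le}. Put $\sL(Y)=H^1Q\sN(Y)$.

Assume (V). Localisation gives $H^i(Y,\Q(n))=0$ for $i\leq0$ and $n\geq 1$. So $\sN(Y)$ has a minimal model $(\Sym W,d)$ whose generators $W=H^*Q\sN(Y)$ lie in degrees $\geq1$. Then $\sL(Y)=W^1$ is a Lie coalgebra, and
\begin{equation}\label{lowdeg}
H^1(\sL(Y))_n=H^1(Y,\Q(n)),\qquad H^2(\sL(Y))_n\subset H^2(Y,\Q(n)).
\end{equation}
It is also the space of indecomposables in $H^0$ of the bar construction $B\sN(Y)$, which is the definition of \cite{BK}.

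We call $Y$ \emph{good} if $W=W^1$. This means that $\sN(Y)\simeq C^*(\sL(Y))$, or equivalently that the cohomology of $B\sN(Y)$ is concentrated in degree zero.

\section{Consequences of the decomposition relations}

For $n\geq2$ the shuffle relations give $\Cor(a,c,\dots,c)=0$ in $\sG_n(F)$. Taking $x=cy$ in \eqref{decomp} then gives invariance under scaling. So there is a natural surjection $\sA(F)\to\sG(F)$.

\begin{lemma}\label{special}
The maps $\Sp_a$ descend to $\sG(F(t))\to\sG(F)$.
\end{lemma}
\begin{proof}
We may take $a=0$ and $n\geq2$. Only \eqref{decomp} needs attention, since each of the other relations involves a single set of points, up to translation.

Let $\ft$ be the Lie algebra with generators $\tau_{ij}=\tau_{ji}$, for distinct $i,j\in\{0,\dots,n\}$, and relations
\[[\tau_{ij},\tau_{kl}]=0,\qquad[\tau_{ij},\tau_{ik}+\tau_{jk}]=0\]
for distinct indices. The subtuples of a tuple of independent variables span a Lie coalgebra. By \eqref{cobracket}, its cobrackets in weight two are orthogonal to these relations. Hence $S$ is a linear form on $\ft$.

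Given points $P_i=(x_i,y_i)$ in the plane over a field, let $\theta_P$ be the homomorphism from the free Lie algebra on that field to $\ft$ which sends $z$ to the sum of the $\tau_{ij}$ with $y_i\neq y_j$ and $z_{ij}=z$. The right side of \eqref{decomp} is $\Cor(0,S\circ\theta_P)$.

Now let $x,y$ be tuples over $F(t)$. For $m\in\Z$ let $\theta_m:\Lie(F)\to\ft$ send $z$ to the sum of the $\tau_{ij}$ for which $t^{-m}z_{ij}$ is defined and has the value $z$ at $0$. A word of $S$ contributes its specialisation to $\Cor(0,S\circ\theta_m)$ if $m$ is the least order of its letters, and it contributes zero otherwise. So the right side of \eqref{decomp} specialises to $\sum_m\Cor(0,S\circ\theta_m)$.

Fix $m$. Translate the configuration $(t^{-m}x_i,y_i)$ and scale it by a power of $t$, so that it has a nonconstant value $\ol P=(\ol x,\ol y)$ at $0$. On generators, $\theta_m=\theta_{\ol P}+\theta'$, where $\theta'$ involves only edges with $\ol P_i=\ol P_j$. The relations of $\ft$ show that the images of $\theta_{\ol P}$ and $\theta'$ commute. So $\theta_m=\theta_{\ol P}+\theta'$ on all Lie words. Also $S\circ\theta'=0$, because the edges of $\theta'$ contain no spanning tree. Therefore $S\circ\theta_m=S\circ\theta_{\ol P}$.

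This form vanishes if $\ol x$ or $\ol y$ is constant, since at most one generator then has nonzero image. For exactly one $m$ neither is constant, and for that $m$ we have $\ol x=\Sp_0x$ and $\ol y=\Sp_0y$. So \eqref{decomp} specialises, modulo shuffle relations, to \eqref{decomp} for $\Sp_0x$ and $\Sp_0y$.
\end{proof}

\begin{lemma}\label{degenerate}
Formula \eqref{cobracket} holds in $\sG(F)$ for all tuples.
\end{lemma}
\begin{proof}
Let $\delta':\sA(F)\to\Lambda^2\sG(F)$ be given by \eqref{cobracket}. It kills every relation of $\sG(F(t))$ among tuples with distinct entries. By Lemma~\ref{special} it kills the specialisations of such relations, and these include all shuffle relations.

Let $y$ be a nonconstant tuple, and put $\tilde y=y+tu$, where $u$ has distinct entries. Choose $x\in F^{n+1}$ generally. Then every tuple in \eqref{decomp} for $(x,\tilde y)$ has distinct entries, and so does every tuple other than $y$ in \eqref{decomp} for $(x,y)$. By the proof of Lemma~\ref{special}, the first relation specialises to the second modulo shuffle relations. So $\delta'$ kills the second, which gives $\delta'(y)=\delta\Cor(y)$.
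\end{proof}

The next argument lowers the degree of a rational function, as in the proof of Rogers' identity in weight two \cite{DS}.

\begin{proposition}\label{euclid}
Let $F$ be algebraically closed and $n\geq2$. An element of $\sG_n(F(t))$ with zero symbol comes from $\sG_n(F)$.
\end{proposition}
\begin{proof}
We first show that $\sG_n(F(t))$ is spanned by $\sG_n(F)$ and the elements $\Cor(t,a_1,\dots,a_n)$ with $a_i\in F$. After scaling and translating, a given tuple $x$ consists of polynomials and has $x_0=0$. We use induction on their largest degree $d$, which we may assume positive.

Let $y_i$ be the coefficient of $t^d$ in $x_i$. Then \eqref{decomp} reduces us to tuples $(0,q_1,\dots,q_n)$ with every $q_k$ monic of degree $d$. If $d=1$, such a tuple has the required form up to translation and sign.

If $d\geq2$, choose a root $b_k$ of $q_k$ and apply \eqref{decomp} with $y=(0,t-b_1,\dots,t-b_n)$. The ratios that occur are
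\[\frac{q_k}{t-b_k}\qquad\text{and}\qquad\frac{q_k-q_l}{b_l-b_k}.\]
These are polynomials of degree less than $d$, and so are the entries of $y$. This completes the induction.

Modulo words with a letter in $F^\times$, the symbol of $\Cor(t,a_1,\dots,a_n)$ is the word $[t-a_1|\dots|t-a_n]$. Indeed, any cut from a vertex other than $t$ has a constant factor. The $t-a$ are linearly independent in $F(t)^\times_\Q/F^\times_\Q$. So if the symbol of an element vanishes, its nonconstant part is a combination of shuffle relations.
\end{proof}

\begin{cor}\label{compare}
For every field $F$, the rule $\Cor(x)\mapsto\Cor(x)$ defines a morphism of Lie coalgebras $\Lf(F)\to\sG(\ol F)$. It is surjective if $F=\ol F$.
\end{cor}
\begin{proof}
If $\rho\in\sA_n(F(t))$ has zero cobracket in $\Lambda^2\Lf(F(t))$, its symbol vanishes. By Proposition~\ref{euclid} its image in $\sG_n(\ol F(t))$ is constant. By Lemma~\ref{special}, $\Sp_0\rho-\Sp_1\rho$ is zero in $\sG_n(\ol F)$. Lemma~\ref{degenerate} gives the compatibility with $\delta$.
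\end{proof}

\section{Frobenius and the quasi-shuffle relation}

Part (i) of the next lemma is known (compare \cite{CMRR,KRS2}). We include its short proof.

\begin{lemma}\label{frob}
{\rm (i)} In $\Lf_n(F)$ we have $\Cor(x_0^p,\dots,x_n^p)=p^n\Cor(x_0,\dots,x_n)$. Hence a correlator with entries in a finite subfield is zero.

{\rm (ii)} If $K=\Fp(t_1,\dots,t_m)$ with $m\geq 1$, the symbol is injective on $\Lf(K)$.
\end{lemma}
\begin{proof}
(i) This is clear for $n=1$. By induction on $n$, the element
\[\Cor(t^p,x_1^p,\dots,x_n^p)-p^n\Cor(t,x_1,\dots,x_n)\]
has zero cobracket. It specialises to zero at $\infty$, and hence also at $x_0$, by \eqref{rigid}.

(ii) Let $\xi\in\Lf_n(K)$ with $n\geq2$ and $\delta\xi=0$. Suppose that $\xi$ is a combination of correlators with entries in $\Fp(t_1,\dots,t_i)$. Apply the embedding $K\to K(t)$ that replaces $t_i$ by $tt_i$, and compare the specialisations at $1$ and $0$. By \eqref{rigid} and invariance under scaling, $\xi$ is a combination of correlators with entries in $\Fp(t_1,\dots,t_{i-1})$. We eventually reach $\Fp$, and then (i) gives $\xi=0$.
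\end{proof}

Let $\sT$ be the quasi-shuffle Hopf algebra \cite{Ho} on the alphabet $F^\times\times\Z_{\geq1}$, in which letters multiply by $(x,n)(x',n')=(xx',n+n')$. Its product is written $*$, and its coproduct is deconcatenation. A word $w=(x_1,n_1)\cdots(x_k,n_k)$ has degree $d=\sum n_i$. We attach to $w$ the sequence
\[(a_0,\dots,a_d)=(1,\,0^{n_1-1},\,x_1,\,0^{n_2-1},\,x_1x_2,\,\dots,\,0^{n_k-1},\,x_1\cdots x_k),\]
where $0^j$ stands for $j$ zeros. For $m\geq0$ put
\[h_m(w)=(-1)^k\Cor(0^m,a_0,\dots,a_d),\qquad h'_m(w)=(-1)^k\Cor(0^{m+1},a_0,\dots,a_{d-1}).\]
We extend $h_m$ and $h'_m$ linearly. The following is a form of \cite[Proposition 3.10]{Ru}.

\begin{lemma}\label{stuffle}
If $u,v$ are nonempty words and $m\geq1$, then $h_m(u*v)=h'_m(u*v)$ in $\Lf(F)$.
\end{lemma}
\begin{proof}
First let the $x_i$ be small complex variables, and let $I$ denote the regularised iterated integral of the forms $dt/(t-a)$. Since $\sum_m\lambda^mI(0;0^m;t)=t^\lambda$, termwise integration gives
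\[(-1)^k\sum_{m\geq 0}\lambda^mI(0;0^m,a_0,\dots,a_{d-1};a_d)=(x_1\cdots x_k)^\lambda\sum_{0<m_1<\dots<m_k}\ \prod_i\frac{x_i^{m_i}}{(m_i+\lambda)^{n_i}}.\]
The right side is multiplicative for $*$. So the coefficient of $\lambda^m$ for $u*v$ is a sum of products of iterated integrals of positive weight.

Modulo products, the symbol of $I(c_0;c_1,\dots,c_n;c_{n+1})$ is that of $\Cor(c_1,\dots,c_{n+1})-\Cor(c_0,\dots,c_n)$; see \cite{CMRR}. Hence $(h_m-h'_m)(u*v)$ has zero symbol. This symbol is a formal expression in the letters $x_i$ and $1-\prod_{i\in J}x_i$, which are multiplicatively independent over $\C$. It therefore also vanishes for independent variables over $\Fp$.

By Lemma~\ref{frob}(ii) the identity holds for independent variables over $\Fp$, and so over $F$. Specialise the variables one at a time to the given elements of $F^\times$. Every tuple involved contains both $0$ and $1$, so its specialisation is obtained by substitution.
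\end{proof}

\begin{proposition}\label{cofree}
Let $\sC$ be a graded quotient Lie coalgebra of $\ol{\Lf(F)}$. Then $H^i(\sC)=0$ for all $i\geq2$.
\end{proposition}
\begin{proof}
Let $D_d\subset\sC$ be spanned by the elements $\Cor(0^m,a_0,\dots,a_j)$ with $j\leq d$, $m\geq 0$ and arbitrary $a_i\in F$. We say that these have \emph{level} at most $d$. We have $D_0=0$. By translation, every correlator of weight $r$ has level at most $r-1$. If $a_0$ or $a_d$ is zero, then $\Cor(0^m,a_0,\dots,a_d)$ lies in $D_{d-1}$. So by scaling, $\fg_d=D_d/D_{d-1}$ is spanned by the $h_m(w)$ with $w$ of degree $d$. In $\fg_d$ we have $h_0(w)=0$ and $h_m'(w)=0$.

Consider the cuts in the cobracket of $\Cor(0^m,a_0,\dots,a_d)$. They are of four kinds.
\begin{enumerate}
\item A cut from $a_i$ to a side $(a_j,a_{j+1})$. One factor involves only the $a$'s. If it has weight $r$, its level is at most $r-1$. The other factor has level at most $d-r$.
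\item A cut from a leading zero to a side $(a_j,a_{j+1})$. The levels are at most $j$ and $d-j-1$.
\item A cut from a leading zero to any other side. One factor consists of zeros, so the term vanishes.
\item A cut from $a_i$ to any other side. These cuts give
\[\sum_{m'+m''=m}\Cor(0^{m'},a_i,\dots,a_d)\wedge\Cor(0^{m''},a_0,\dots,a_i).\]
The total level is at most $d$, and it is less than $d$ if $a_i=0$.
\end{enumerate}
So the filtration is compatible with $\delta$, and $\fg=\bigoplus\fg_d$ is a Lie coalgebra graded by level and by weight. In $\fg$ we have
\begin{equation}\label{deconc}
\delta h_m(w)=\sum_{w=uv}\ \sum_{m'+m''=m}h_{m'}(v)\wedge h_{m''}(u).
\end{equation}
The filtration is finite in each weight, so it suffices to prove the proposition for $\fg$.

Fix $N$. The components of $\fg$ whose weight exceeds $N$ times their level form a coideal. Let $\fg'$ be the quotient. It agrees with $\fg$ in weights $\leq N$. The sum $h(w)=\sum_mh_m(w)$ is finite in $\fg'$. By Lemma~\ref{stuffle} and \eqref{deconc}, $-h$ is a morphism of Lie coalgebras from the indecomposables of $\sT$ to $\fg'$. It takes degree to level.

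This morphism is surjective. To see this, let $w_j$ be obtained from $w$ by raising each $x_i$ to the power $p^j$. By Lemma~\ref{frob}(i),
\[h(w_j)=\sum_mp^{j(m+d)}h_m(w).\]
The Vandermonde determinant shows that every $h_m(w)$ is in the image.

We finish with the dual of the Shirshov--Witt theorem on subalgebras of free Lie algebras. The Hopf algebra $\sT$ maps onto the coenveloping Hopf algebra $\mathcal{U}$ of $\fg'$. So $\sT$ is a cofree $\mathcal U$-comodule \cite[\S4]{MM}. Detaching the last letter of a word gives an exact sequence of comodules
\[0\to\Q\to\sT\to\sT\otimes\Q[F^\times\times\Z_{\geq1}]\to0.\]
This is an injective resolution of length one, so $H^i(\fg')=0$ for $i\geq2$. As $N$ was arbitrary, the proof is complete.
\end{proof}

\section{Chern classes and the rank filtration}

\emph{We assume {\rm (V)} from now on.} Let $\Lambda\to\sN(F)$ be the map from the free algebra on $\sN_1(F)=F_\Q^\times[-1]$. On cohomology it is the symbol map. Put $\ol\sN=\sN(F)\otimes_\Lambda\Q$. In weights $\geq 2$, the algebras $\ol\sN$ and $\sN(F)$ have the same indecomposables.

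\begin{proposition}\label{edge}
There is a morphism of Lie coalgebras $e:\sG(F)\to\sL(F)$, natural in $F$ and equal to the identity of $F^\times_\Q$ in weight one, with the following property. For $n\geq2$, the map
\[H^i(\ol\sN)_n\to H^i(Q\sN(F))_n\]
is zero if $i\geq2$, and its image lies in $e(\sG_n(F))$ if $i=1$.
\end{proposition}
\begin{proof}
Put $\sB=\bigoplus_n\sN_n(F)[2n]$. Shift $\Lambda$ in the same way, and put $\ol\sB=\sB\otimes_\Lambda\Q$.

\emph{Step 1: coherence.} Let $\sX$ be a finite product of stacks $BGL_m$ over $\Fp$. By Quillen's theorem, $\sN(\Fp)=\Q$. The projective bundle formula then shows that $\bigoplus_nR\Gamma(\sX,\Q(n))[2n]$ is concentrated in degree zero. It is the rational Chow ring $CH^*(\sX)$, a polynomial ring on Chern classes. Pulling back to the groupoid of $F$-points gives a map of graded $E_\infty$-algebras
\[CH^*(\sX)\to\sB^{\sX(F)},\]
natural in $\sX$.

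Let $\ol{CH}{}^*(\sX)$ be the quotient of $CH^*(\sX)$ by the ideal generated by $CH^1(\sX)$, and let $q^*(\sX)$ be the space of indecomposables. As the ring is polynomial, these agree with their derived versions. So they map naturally to $\ol\sB{}^{\sX(F)}$ and $(Q\sB)^{\sX(F)}$.

All three sources are discrete. Consequently, over any diagram of such stacks, a compatible family of elements of $CH^n$, $\ol{CH}{}^n$ or $q^n$ gives a coherent family of maps from the $F$-points to $\sB_n$, $\ol\sB_n$ or $(Q\sB)_n$ respectively. Identities between such families of elements give coherent homotopies.

\emph{Step 2: the map $e$.} The top Chern class is multiplicative for direct sums. By Step 1 it defines a map of graded $E_\infty$-algebras $R\to\sB$. Let $e$ be the induced map on $H_{2n-1}(Q(-))_n$. In weight one it is $c_1$. A map of algebras respects the quadratic parts of the differentials of minimal models. The other quadratic terms for $R$ involve the generator of weight one and homological degree zero, which maps to zero. So $e$ commutes with the cobrackets.

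\emph{Step 3: the rank filtration.} Let $\sV=\coprod_mBGL_m$. The K-theory spectrum of $F$ comes from Segal's $\Gamma$-space $J\mapsto\sV(F)^J$, where $J$ is a finite set. Let $\mathbf K$ be its rationalisation, and let $\mathbf K_m$ be the part given by families $(V_j)_{j\in J}$ of total rank at most $m$. The graded pieces of the $\Gamma$-space have chains $J\mapsto(R^{\otimes J})_m$. Hence
\[\mathbf K_m/\mathbf K_{m-1}\simeq(QR)_m,\]
by the description of indecomposables through iterated bar constructions \cite[\S13]{GKR1}.

Tensoring with lines gives an action of $BF^\times$ that preserves the filtration. We denote homotopy orbits by a subscript $h$. They are computed from the $F$-points of the diagram $(BGL_1)^l\times\sV^J$, with $l\geq0$. Let $n\geq 2$. By \eqref{vanishing}, $(\mathbf K/\mathbf K_{n-1})_h$ has no homotopy below degree $2n-1$. Its homotopy in that degree is spanned by the image of $\sG_n(F)$.

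The Chern character is an equivalence $\mathbf K\to\sB$. Since $\ch(V\otimes L)=\ch(V)\exp c_1(L)$, it is linear over the map of algebras $\exp c_1:C_*(BF^\times)\to\Lambda$. This last map is an equivalence, as it is the identity of $\Lambda^*F^\times_\Q$ on homology. So we obtain an equivalence $\mathbf K_h\simeq\ol\sB$. It is given by the family of classes $\ch(V_j)\in\ol{CH}{}^*$.

The composite $\mathbf K_h\to\ol\sB_n\to(Q\sB)_n$ is therefore given by the classes
\[\ch_n(V_j)=\frac{(-1)^{n-1}}{(n-1)!}\,c_n(V_j)\ \in q^n.\]
These vanish when the total rank is less than $n$, so the composite factors through $(\mathbf K/\mathbf K_{n-1})_h$. In total rank $n$, the class $c_n(V_j)$ vanishes unless $V_j$ is the only nonzero member of the family, and then it is the top Chern class. So the induced map $(QR)_n\to(Q\sB)_n$ is a nonzero multiple of the map of Step 2. Since $H^i(\ol\sN)_n=\pi_{2n-i}\ol\sB_n$, the proposition follows.
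\end{proof}

\section{Generators for the motivic Lie coalgebra}

\begin{lemma}\label{purity}
{\rm (i)} For an extension of fields $F\subset F'$, the map $\sL(F)\to\sL(F')$ is injective.

{\rm (ii)} If $Y$ has function field $K$, then $\sL(Y)\to\sL(K)$ is injective. An element of $\sL_n(K)$, $n\geq2$, whose cobracket lies in $\Lambda^2\sL(Y)$ belongs to $\sL(Y)$.
\end{lemma}
\begin{proof}
A morphism of Lie coalgebras that is injective on $H^1$ is injective, by induction on the weight. Rational motivic cohomology injects under field extensions, by transfer and specialisation. With \eqref{lowdeg}, this proves (i).

For $n\geq2$, localisation and (V) show that $H^i(Y,\Q(n))\to H^i(K,\Q(n))$ is bijective for $i=1$ and injective for $i=2$. For $n=i=1$ it is injective. So $\sL(Y)\subset\sL(K)$. If $\delta\xi\in\Lambda^2\sL(Y)$, then $\delta\xi$ is a cocycle of $\sL(Y)$ that becomes exact over $K$. By \eqref{lowdeg} it equals $\delta\xi'$ for some $\xi'\in\sL(Y)$. Then $\xi-\xi'$ lies in $H^1(K,\Q(n))=H^1(Y,\Q(n))$.
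\end{proof}

By Corollary~\ref{compare} and Lemma~\ref{purity}(i), the rule $\Cor(x)\mapsto e(\Cor(x))$ defines a natural morphism of Lie coalgebras
\[r:\Lf(F)\to\sL(F).\]
It has the same image as $e$, and it is an isomorphism in weight one.

\begin{proposition}\label{span}
For every field $F$, the map $r$ is surjective and $F$ is good.
\end{proposition}
\begin{proof}
Let $\sC$ be the image of $r$, and let $(\Sym W,d)$ be the minimal model of $\sN(F)$. We prove by induction on the weight $n$ that $W_n=\sC_n$, placed in degree one. This is clear for $n=1$.

A model for $\ol\sN$ is the quotient of $\Sym W$ by the ideal generated by $W_1$. By induction, its decomposable part in weight $n$ is the part of $C^*(\ol\sC)_n$ in degrees $\geq2$.

Let $w\in W_n$ have degree $i\geq1$. Its differential in $\ol\sN$ is a cocycle in $C^{i+1}(\ol\sC)_n$. By Proposition~\ref{cofree} it equals $dc$ for some $c\in C^i(\ol\sC)_n$. So $w-c$ is a cocycle of $\ol\sN$. If $i\geq2$, then $c$ is decomposable, and Proposition~\ref{edge} gives $w=0$. If $i=1$, then $c\in\sC_n$, and the same proposition gives $w-c\in\sC_n$.
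\end{proof}

\section{Localisations of the affine line}

Call a tuple of functions on $Y$ \emph{admissible} if the difference of any two entries is zero or a unit.

\begin{lemma}\label{restrict}
Let $x$ be an admissible tuple on $Y$, and let $K$ be the function field. Then $r(\Cor(x))\in\sL(K)$ belongs to $\sL(Y)$. Its restriction to a closed point with infinite residue field $k$ is $r(\Cor(\ol x))$, where $\ol x$ is the value of $x$ there.
\end{lemma}
\begin{proof}
Both assertions are clear in weight one. Subtuples of $x$ are admissible. So the first assertion follows by induction from \eqref{cobracket} and Lemma~\ref{purity}(ii).

For the second, let $\sO$ be the local ring of the point and let $y_0,\dots,y_n$ be indeterminates. Let $\sO'$ be the localisation of $\sO[y]$ with residue field $k(y)$. Write \eqref{decomp} for $(x,y)$ over $K(y)$ and for $(\ol x,y)$ over $k(y)$. The two relations correspond term by term.

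The edges in each term form a tree, so the denominators in that term are independent variables. The nonzero $z_e$ in the term are therefore units of $\sO'$ with algebraically independent residues. Hence they lie in a subfield of $\sO'$. The same is true of the $y_i$.

For a tuple in a subfield of $\sO'$, compatibility with restriction to $k(y)$ is just the naturality of $e$ for embeddings of fields. So the assertion holds after pulling back from $\sO$ to $\sO'$. Here we use $\sL(\sO')\subset\sL(K(y))$. We conclude by Lemma~\ref{purity}(i) for $k\subset k(y)$.
\end{proof}

Let $E$ be an infinite finitely generated field, and put $K=E(t)$. Well-order the closed points of $\mathbb{A}^1_E$ so that their degrees do not decrease. For a closed point $P$, let $U_P$ be obtained from $\mathbb A^1_E$ by removing all earlier points.

A tuple in the residue field $k(P)$ lifts uniquely to a tuple of polynomials of degree less than $\deg P$. \emph{This lift is admissible on $U_P$}, since a nonzero polynomial of degree less than $\deg P$ vanishes only at earlier points. By Proposition~\ref{span} and Lemma~\ref{restrict}, the restriction $\sL(U_P)\to\sL(P)$ is therefore surjective. Put
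\[M_P=\Q\otimes_{\sN(U_P)}\sN(P),\qquad I_P=\ker\bigl(\sL(U_P)\to\sL(P)\bigr).\]

\begin{lemma}\label{basstate}
Every $U_P$ is good. The cohomology of $M_P$ is concentrated in degree zero, and its space of indecomposables is $I_P$.
\end{lemma}
\begin{proof}
We use transfinite induction. The affine line is good by homotopy invariance and Proposition~\ref{span}. Limit steps follow from continuity.

Suppose that $U=U_P$ is good, and let $U'=U\setminus\{P\}$. The complex $QM_P$ is the cone of $Q\sN(U)\to Q\sN(P)$. Both $U$ and $P$ are good, and the map is surjective on $H^1$. So $QM_P$ is $I_P$ in degree zero, and $M_P\simeq\Sym I_P$.

Localisation gives a triangle of $\sN(U)$-modules
\begin{equation}\label{gysin}
\sN(U)\to\sN(U')\to\sN(P)(-1)[-1],
\end{equation}
where $(-1)$ raises the weight by one. So the augmentation ideal of the algebra $A=\Q\otimes_{\sN(U)}\sN(U')$ is $M_P(-1)[-1]$, which lies in degree one. The bar construction of $A$ then lies in degree zero, and $QA$ lies in degree one. The triangle $Q\sN(U)\to Q\sN(U')\to QA$ shows that $U'$ is good.
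\end{proof}

Let $v$ be the valuation of $K$ at $P$, viewed as a linear form on $K^\times_\Q$ and extended by zero to higher weights. On both $\sL(K)$ and $\Lf(K)$ we define the \emph{residue}
\[\partial=(1\otimes v)\circ\delta.\]
It lowers the weight by one and commutes with $r$.

\begin{proposition}\label{lift}
Let $n\geq2$. Every $u\in I_P$ of weight $n$ is the residue of an element $\zeta\in\sL_{n+1}(K)$.
\end{proposition}
\begin{proof}
Keep the notation $U,U'$. Choose commutative differential graded models $N\subset N'$ of $\sN(U)\to\sN(U')$ that equal $\Q$ in weight zero. A subscript $+$ denotes the part of positive weight. Represent $v$ by a chain map $N'_1/N_1\to\Q[-1]$, extended by zero to the other weights.

Let $Z$ be the subcomplex of the bar construction $BN'$ spanned by the words
\[[a_1|\dots|a_j|b],\qquad j\geq0,\quad a_i\in N_+,\quad b\in N'_+.\]
It contains $(BN)_+$. By \eqref{gysin}, the quotient is quasi-isomorphic to $M_P(-1)$. Since $U$ is good, $H^1(BN)=0$. So $H^0(Z)\to H^0(M_P)(-1)$ is surjective.

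The augmentation of $\sN(P)$ induces a map of algebras $M_P\to BN$. On indecomposables it is the boundary map of the cone in Lemma~\ref{basstate}, that is, the inclusion $I_P\subset\sL(U)$. The composite $Z\to M_P(-1)\to BN(-1)$ is given, up to sign, by
\[[a_1|\dots|a_j|b]\mapsto v(b)[a_1|\dots|a_j].\]
This is $(1\otimes v)\Delta$, where $\Delta$ is deconcatenation. So there is a class $\tilde\zeta\in H^0(Z)$ of weight $n+1$ such that $(1\otimes v)\Delta\tilde\zeta$ represents $u$ modulo products.

On the other hand $(v\otimes1)\Delta\tilde\zeta=0$, because the first letter of each word either lies in $N$ or has weight $n+1$. The cobracket is the antisymmetrisation of $\Delta$. So up to sign, the image of $\tilde\zeta$ in $\sL(U')\subset\sL(K)$ is the required $\zeta$.
\end{proof}

\section{The relations, and the proof of Theorem 1}

\begin{lemma}\label{residue}
Let $k$ be a field, let $\alpha\in k$, and let $\partial$ be the residue on $\Lf(k(t))$ at $t=\alpha$. Then $\Sp_\alpha(\partial\eta)=0$ for every $\eta\in\Lf_{n+1}(k(t))$ with $n\geq2$.
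\end{lemma}
\begin{proof}
Let $\eta=\Cor(x_0,\dots,x_{n+1})$. After translating and scaling, we may assume that the tuple is regular at $\alpha$ with nonconstant value. Let $x^{(j)}$ be the tuple with $x_j$ omitted. By \eqref{cobracket},
\[\partial\eta=\sum_{j:\ x_j\neq x_{j+1}}v(x_{j+1}-x_j)\bigl(\Cor(x^{(j)})-\Cor(x^{(j+1)})\bigr).\]
If the coefficient of a term is nonzero, then $x_j(\alpha)=x_{j+1}(\alpha)$. In that case $x^{(j)}$ and $x^{(j+1)}$ have the same nonconstant value at $\alpha$, up to cyclic permutation. So the term specialises to zero.
\end{proof}

\begin{proposition}\label{inject}
For every field $F$, the map $r:\Lf(F)\to\sL(F)$ is injective.
\end{proposition}
\begin{proof}
If $F$ is algebraic over $\Fp$, then $\Lf(F)=0$ by Lemma~\ref{frob}(i). So assume that it is not.

Suppose $r(\xi)=0$, where $\xi$ is a combination of correlators of weight $n\geq2$. Their entries lie in an infinite finitely generated subfield $k$, and we regard $\xi$ as an element of $\Lf_n(k)$. By Lemma~\ref{purity}(i), $r(\xi)=0$ in $\sL(k)$. It suffices to show that $\xi=0$ in $\Lf(k)$.

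Since $\Fp$ is perfect, $k=E(\alpha)$, where $E=\Fp(t_1,\dots,t_m)$ with $m\geq1$ and $\alpha$ is separable over $E$. Let $P$ be the corresponding point of $\mathbb A^1_E$, and put $K=E(t)$. Lift the entries of $\xi$ to polynomials of degree less than $\deg P$. This gives an element $\tilde\xi\in\Lf_n(K)$.

By Lemma~\ref{restrict}, $r(\tilde\xi)$ lies in $\sL(U_P)$ and restricts to $r(\xi)=0$ at $P$. By Proposition~\ref{lift}, $r(\tilde\xi)=\partial\zeta$ for some $\zeta\in\sL_{n+1}(K)$. By Proposition~\ref{span}, $\zeta=r(\eta)$ for some $\eta\in\Lf_{n+1}(K)$. Thus
\[r(\tilde\xi-\partial\eta)=0.\]
The map $r$ preserves symbols, and $K$ is purely transcendental over $\Fp$. So Lemma~\ref{frob}(ii) gives $\tilde\xi=\partial\eta$ in $\Lf(K)$.

Now extend scalars from $K$ to $k(t)$. The valuation at $t=\alpha$ restricts to $v$ on $K$. Lemma~\ref{residue} gives
\[\xi=\Sp_\alpha\tilde\xi=\Sp_\alpha(\partial\eta)=0.\qedhere\]
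\end{proof}

\noindent\emph{Proof of Theorem~\ref{main}.} Assume (a). For finite $F$, all the groups in question vanish in positive weight. For infinite $F$, Propositions~\ref{span} and \ref{inject} show that $r$ is an isomorphism and that $\sN(F)\simeq C^*(\Lf(F))$. Taking cohomology gives (b).

If $F$ is algebraically closed, then $r$ is the composite of the surjection $\Lf(F)\to\sG(F)$ of Corollary~\ref{compare} with $e$. Both maps are therefore isomorphisms, and (c) follows.

Conversely, either of (b) and (c) gives the vanishing in (V) for algebraically closed fields. The general case follows, because rational motivic cohomology injects under field extensions. \qed

\medskip
We return to the groups $L_m(F)$ of \cite{NS}. By Theorem 1 of that paper, their rationalisations lie in a long exact sequence with the symbol maps $\Lambda^mF^\times_\Q\to K_m(F)_\Q$. The exterior algebra $\Lambda^*F^\times_\Q$ is a subcomplex of $C^*(\Lf(F))$.

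\begin{cor}\label{closedform}
Assume {\rm (V)}, and let $F$ be an infinite field of characteristic $p$. For every $m\geq1$,
\[L_m(F)\otimes\Q\ \cong\ \bigoplus_nH^{2n-m-1}\bigl(C^*(\Lf(F))/\Lambda^*F^\times_\Q\bigr)_n.\]
\end{cor}
\begin{proof}
By Theorem~\ref{main}, the inclusion of the subcomplex induces the symbol maps on cohomology. So each side is an extension of the kernel of the symbol map in degree $m$ by its cokernel in degree $m+1$.
\end{proof}

For $m=2$ the right side is $\Lf_2(F)$, the rational pre-Bloch group, in agreement with the last section of \cite{NS}. For $m=3$ it is the cokernel of $\Lf_3(F)\to\Lf_2(F)\otimes F^\times_\Q$.

\begin{remark}
Two cases of the conjectures remain open even under (V) or its analogue. For a field $F$ of characteristic $p$ that is not algebraically closed, we have shown that $\sL(F)$ is the image of $\sG(F)$ in $\sG(\ol F)$. We do not know whether $\sG(F)\to\sG(\ol F)$ is injective. In characteristic zero, the main missing ingredient is Proposition~\ref{cofree} for finitely generated fields. Its proof above separates the weights by means of Frobenius, for which we have no substitute.
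\end{remark}

\end{document}
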